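\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\gE}{g_{\mathbb E}}
\newcommand{\bg}{\bar g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hm}{\mathcal H^{n-1}}
\newcommand{\VFto}{\stackrel{\mathcal{VF}}{\longrightarrow}}

\begin{document}

\title[Stability of the Spacetime Positive Mass Theorem]{Stability of the Spacetime Positive Mass Theorem Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

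\begin{abstract}
Bryden, Khuri, and Sormani showed that spherically symmetric initial data of small mass are graphs in static spacetimes close to Minkowski space, and conjectured that the symmetry is not needed. We prove a stability theorem of this kind without symmetry, in all dimensions $n\geq3$. Only the invariant mass $m=\sqrt{E^2-|P|^2}$ is assumed to be small. Horizons are allowed, and no uniform control of the asymptotics or of the second fundamental form is required. The bases of the static spacetimes converge to Euclidean space in the pointed volume preserving intrinsic flat sense. Outside a set with boundary area $O(m^{(n-1)/(n-2)})$, which is the optimal order, they also converge in the pointed measured Gromov-Hausdorff sense, and the second fundamental forms of the graph and of the data differ by $O(\sqrt m)$ in $L^2$. In spherical symmetry this $L^2$ estimate holds on the entire base.
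\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

In this paper an initial data set $(M^n,g,k)$, $n\geq3$, consists of a smooth, connected, oriented, complete Riemannian manifold with compact (possibly empty) boundary, and a smooth symmetric 2-tensor $k$. Its energy and momentum densities are defined by
\begin{equation}
2\mu=R_g+(\Tr_gk)^2-|k|_g^2,\qquad J=\dv_g\big(k-(\Tr_gk)g\big),
\end{equation}
and the dominant energy condition is the inequality $\mu\geq|J|_g$. The data are \emph{asymptotically flat} if the complement of a compact set has coordinates $x$, ranging over the exterior of a ball in $\R^n$, in which
\begin{equation}\label{AF}
g_{ij}-\delta_{ij}\in W^{2,p}_{-\sigma},\qquad k_{ij}\in W^{1,p}_{-1-\sigma},\qquad \mu,J\in L^1
\end{equation}
for some $p>n$ and $\frac{n-2}2<\sigma<n-2$. These are the weighted Sobolev spaces of \cite{Bartnik}, and we may assume that $\sigma$ is not an integer. With $r=|x|$, it follows that $|g-\delta|+r|\partial g|+r|k|=O(r^{-\sigma})$. The ADM energy and momentum are
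\begin{equation}
\begin{split}
E&=\frac{1}{2(n-1)\omega_{n-1}}\lim_{r\to\infty}\int_{S_r}(g_{ij,i}-g_{ii,j})\nu^j,\\
P_i&=\frac{1}{(n-1)\omega_{n-1}}\lim_{r\to\infty}\int_{S_r}\big(k_{ij}-(\Tr_gk)g_{ij}\big)\nu^j,
\end{split}
\end{equation}
where $\omega_{n-1}$ is the area of the unit sphere.

Let $\theta_\pm=H\pm\Tr_{\partial M}k$ be the null expansions of $\partial M$ for the normal pointing into $M$. We call the data \emph{admissible} if they are asymptotically flat, obey the dominant energy condition, and each boundary component has $\theta_+\leq0$ or $\theta_-\leq0$. They are \emph{strict} if moreover $\mu>|J|_g$ everywhere and the boundary inequalities are strict. Data with several asymptotically flat ends become admissible when all ends but one are cut off along large spheres. Admissible data satisfy $E\geq|P|$ (see \cite{EHLS,HKLZ}; this also follows from Lemma \ref{strict} and Proposition \ref{conf} below), and their mass is $m=\sqrt{E^2-|P|^2}$. The form of the positive mass theorem that we use is the following.

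\begin{thm}[Positive Energy Theorem]\label{PET}
Admissible initial data without boundary have $E\geq0$.
\end{thm}

This is due to Schoen and Yau \cite{SY} for $n=3$, to Eichmair \cite{EichmairJang} for $n\leq7$, and to Witten \cite{Witten} (see also \cite{Bartnik}) for spin manifolds. The remaining cases were obtained in the recent preprints of Brendle and Wang \cite{BW} and of Hirsch, Khuri, Lesourd, and Zhang \cite{HKLZ}. We rely on those preprints only for non-spin manifolds with $n\geq8$. See Remark \ref{decayrmk} concerning the decay hypotheses.

Stability will be formulated as in the work of Bryden, Khuri, and Sormani \cite{BKS}. For $f\in C^\infty(M)$ put
\begin{equation}
\bg=g+df^2,\qquad W=\sqrt{1+|\nabla f|_g^2},\qquad h=W^{-1}\nabla_g^2f.
\end{equation}
Then $x\mapsto(f(x),x)$ embeds $(M,g)$ isometrically into the static spacetime $(\R\times M,-dt^2+\bg)$, with second fundamental form $h$. We call $(M,\bg)$ the \emph{base}. If the base is Euclidean and $h=k$, then the data are a slice of Minkowski space.

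The main theorem of \cite{BKS} concerns uniformly asymptotically flat, spherically symmetric sequences with no interior horizons and with $m_j\to0$. Let $\Omega_A^j$ be the region inside the symmetry sphere $\Sigma_A^j$ of area $A=\omega_{n-1}\rho_A^{n-1}$, and let $T_D$ denote a tubular neighborhood of radius $D>\rho_A$. It is shown there that, for suitable $f_j$,
\begin{equation}\label{VF}
\big(\Omega_A^j\cap T_D(\Sigma_A^j),\bg_j\big)\VFto\big(B_0(\rho_A),\gE\big).
\end{equation}
This means that the intrinsic flat distance $d_{\mathcal F}$ of Sormani and Wenger \cite{SW} tends to zero and the volumes converge. If $\|k_j\|_{L^2}$ is bounded, it is also shown that $h_j-k_j\to0$ on these regions in every Lebesgue norm with exponent less than $2$. Conjecture 1.3 of \cite{BKS} asks for the same conclusions without symmetry, for suitably defined regions $\Omega_A^j$ and under the hypothesis $E_j\to0$. The case $m_j\to0$ is raised there as a further possibility.

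For $k\neq0$ we know of no earlier result on this conjecture without symmetry; Schaal \cite{Schaal} treated the analogous problem for the Penrose inequality in spherical symmetry. Much more is known when $k=0$. After the rotationally symmetric case was settled by Lee and Sormani \cite{LS}, Dong and Song \cite{DS} proved in dimension three that manifolds of small mass converge to Euclidean space in the pointed measured Gromov-Hausdorff sense once sets of small boundary area are removed, as conjectured by Huisken and Ilmanen \cite{HI}. Wang and Zhang \cite{WZ} recently extended this to all dimensions.

By an \emph{excised set} we mean a relatively compact open set $Z\subset M$ that contains $\partial M$ and has smooth frontier $\partial Z$ and connected complement. The length metric of $(M\setminus Z,\bg)$ is denoted by $\hat d$. In statements about intrinsic flat convergence, subsets of the base carry the restriction of the distance of $(M,\bg)$.

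\begin{thm}\label{main}
Let $(M^n_j,g_j,k_j)$ be admissible initial data with $m_j\to0$, and fix numbers $\mm_j>m_j$ tending to zero, for instance $2m_j$ if $m_j>0$. There are functions $f_j\in C^\infty(M_j)$, excised sets $Z_j$, and embeddings $\Phi_j:M_j\setminus Z_j\to\R^n$ such that
\begin{equation}\label{mainest}
\area_{\bg_j}(\partial Z_j)\leq C(n)\,\mm_j^{\frac{n-1}{n-2}},\qquad
\int_{M_j\setminus Z_j}|h_j-k_j|_{\bg_j}^2\,dV_{\bg_j}\leq C(n)\,\mm_j,
\end{equation}
and such that the following hold for every choice of points $o_j\in M_j\setminus Z_j$. Translate $\Phi_j$ so that $\Phi_j(o_j)=0$, and set $\Omega_A^j=\Phi_j^{-1}(B_0(\rho_A))$ and $\Sigma_A^j=\Phi_j^{-1}(\partial B_0(\rho_A))$.
\begin{enumerate}
\item[(a)] The convergence \eqref{VF} holds for all $A>0$ and $D>\rho_A$.
\item[(b)] The entire bases $(M_j,\bg_j,o_j)$ converge to Euclidean space in the pointed volume preserving intrinsic flat sense: $B_{\bg_j}(o_j,\rho)\VFto B_0(\rho)$ for almost every $\rho$, and $\vol_{\bg_j}(Z_j\cap B_{\bg_j}(o_j,\rho))\to0$. For almost every $D>\rho_A$, \eqref{VF} remains true with $\Omega_A^j\cup Z_j$ in place of $\Omega_A^j$.
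\item[(c)] The spaces $(M_j\setminus Z_j,\hat d_j,dV_{\bg_j},o_j)$ converge to Euclidean space in the pointed measured Gromov-Hausdorff sense.
\end{enumerate}
\end{thm}

This confirms the conjecture of \cite{BKS}, in the stronger form with $m_j\to0$, for the regions lying between $\partial Z_j$ and $\Sigma_A^j$. The hypotheses on uniform asymptotics, horizons, and $\|k_j\|_{L^2}$ are all removed, and the exponent $2$ is reached. The theorem is deduced from an estimate for a single initial data set.

\begin{thm}\label{quant}
Let $(M^n,g,k)$ be admissible, let $\mm>m$ and $0<\epsilon<\frac12$, and put $\ell=\mm^{1/(n-2)}$ and $N=2n+6$. There are $f\in C^\infty(M)$, an excised set $Z$, and a diffeomorphism $\Phi$ from $M\setminus Z$ onto a closed domain in $\R^n$ with bounded complement, such that with $C=C(n)$:
\begin{enumerate}
\item[(i)] $\area_{\bg}(\partial Z)\leq C\ell^{n-1}$;
\item[(ii)] $\int_{M\setminus Z}\big(|h-k|_{\bg}^2+\mu-|J|_g\big)dV_{\bg}\leq C\mm$;
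\item[(iii)] $d\Phi$ distorts $\bg$-lengths by a factor of at most $2$, and by at most $1+\epsilon$ outside the preimage of $C\epsilon^{-N}$ balls of radius $\ell$;
\item[(iv)] $\big|\hat d(x,y)-|\Phi(x)-\Phi(y)|\big|\leq\epsilon|\Phi(x)-\Phi(y)|+C\epsilon^{-N}\ell$ on $M\setminus Z$.
\end{enumerate}
\end{thm}

The area bound does not depend on $\epsilon$, which gives something new even when $k=0$ and $\partial M=\emptyset$. In that case we may take $f=0$ outside $Z$, and \eqref{mainest} removes the unbounded factor by which the area bounds of \cite{DS,WZ} exceed $m^{(n-1)/(n-2)}$ along a convergent sequence. For $n=3$ this is the bound $16\pi m^2$ conjectured by Ilmanen (see \cite{DS}), up to the value of the constant.

One limitation should be stated. By (b) the intrinsic flat convergence does not require the removal of $Z_j$, but we prove no estimate for $h_j-k_j$ on $Z_j$. On full metric balls we therefore obtain only convergence in measure, and we do not know whether convergence in a Lebesgue norm can always be arranged there. In the setting of \cite{BKS} nothing has to be removed.

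\begin{thm}\label{sph}
Let $(M^n,g,k)$ be spherically symmetric and asymptotically flat in the sense of \cite{BKS}, satisfy the dominant energy condition, and have no horizons except that $\partial M$, if nonempty, is one. Let $f$ be the solution of Jang's equation given by \cite[Theorem 4.1]{BKS}. Then on the entire base
\begin{equation}\label{sphest}
\int|h-k|^2_{\bg}\,dV_{\bg}\leq35\,n(n-1)\omega_{n-1}\,m .
\end{equation}
Any sequence of such data with $m_j\to0$ satisfies \eqref{VF} for the regions inside the symmetry spheres, with no uniformity assumption on the asymptotics.
\end{thm}

We now outline the proofs and indicate where the ideas come from. For $a\in\R^n$ let
\begin{equation}\label{Ea}
E_a=\sqrt{1+|a|^2}\,E-a\cdot P,\qquad\text{so that}\qquad\inf_aE_a=m .
\end{equation}
In Section \ref{sec3} we solve a regularized Jang equation with $f$ asymptotic to $a\cdot x$, and show that the graph carries the energy $E_a$. This is what lets the mass replace the energy. The regularization by a compactly supported capillary term is taken from Brendle and Wang \cite{BW}. As in their work it is never removed, so singular limits do not arise. In Section \ref{sec4} we discard the part of the graph on which the regularization matters by shielding, in the spirit of Lesourd, Unger, and Yau \cite{LUY}; see also \cite{BW,Tsang}. A conformal change then yields new strict data, whose energy falls short of $E_a$ by an integral controlling $h-k$.

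In Section \ref{sec5} the same construction is applied $n$ more times, to the new data, in order to produce coordinates. The use of asymptotically linear minimal graphs as coordinates, with Hessians controlled by a conformal change and the positive mass inequality, is due to Wang and Zhang \cite{WZ}. The outcome is one function of small Dirichlet energy on $\R^n$ that measures the failure of the base to be flat. Section \ref{sec6} refines the excision argument of Dong and Song \cite{DS} by treating small and large scales separately, which gives the optimal order. In Section \ref{sec7} we fold the graph just inside $Z$, so that $Z$ neither provides shortcuts nor contributes volume. Theorem \ref{sph} is proved in Section \ref{sec8} by an ODE argument, and Theorems \ref{main} and \ref{quant} in Section \ref{sec9}.

\section{Examples}\label{sec2}

\begin{example}
Consider the time-symmetric Schwarzschild exterior of mass $m$. Every hypersurface enclosing the horizon has $g$-area at least $\omega_{n-1}(2m)^{(n-1)/(n-2)}$, and $\bg\geq g$ for every $f$. Hence the power of the mass in the area bound cannot be improved. The power in the $L^2$ bound is the only one compatible with scaling.
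\end{example}

\begin{example}
Boosted slices of Schwarzschild spacetimes can have $E_j=1$ and $m_j\to0$. Theorem \ref{main} applies to them. The infimum in \eqref{Ea} is attained at $a_j=P_j/m_j$, so the asymptotic slopes of the graphs diverge. The constants in Theorem \ref{quant} must therefore be independent of the slope.
\end{example}

\begin{example}\label{draw}
Kazaras and Xu \cite[Corollary 1.8]{KX} used drawstrings to disprove the intrinsic flat stability conjecture of \cite{LS}. Their manifolds have $k=0$ and masses tending to zero, but distances collapse along a curve. The function $f=0$ solves Jang's equation on them and does not give a Euclidean limit. Thus in Theorem \ref{main}(b) one cannot simply use the Jang graph, and some modification inside $Z_j$ is needed.
\end{example}

\section{Jang's Equation with Prescribed Slope}\label{sec3}

In this section and the next, unspecified constants may depend on the data and on $a$, but not on the parameter $\tau$ introduced below.

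\subsection{Passing to Strict Data}
The following lemma uses a supersolution of the kind considered by Jaracz \cite{Jaracz}. It is important for us that the comparison be uniform in $f$.

\begin{lem}\label{strict}
Let $(M,g,k)$ be admissible. There is a bounded smooth function $\varphi>0$ such that for small $t>0$ the data $g_t=e^{2t\varphi}g$, $k_t=e^{t\varphi}k$ are strict, $(E_t,P_t)\to(E,P)$ as $t\to0$, and for every $f\in C^\infty(M)$
\begin{equation}\label{transfer}
|h-k|^2_{\bg}+\mu-|J|_g\leq3\big(|h_t-k_t|^2_{\bg_t}+\mu_t-|J_t|_{g_t}\big).
\end{equation}
Here the subscript $t$ marks quantities formed from $g_t$, $k_t$, and $f$.
\end{lem}

\begin{proof}
We construct $\varphi$ with $\mathfrak w:=-\Delta\varphi-|k||\nabla\varphi|>0$ on $M$ and $\partial_\nu\varphi<0$ on $\partial M$, where $\nu$ points into $M$. Since $\sigma>\frac12$, the function $\varphi_\infty=r^{2-n}-r^{3/2-n}$ has $\mathfrak w\geq cr^{-n-1/2}$ for $r\geq R/2$ when $R$ is large. Inside $S_R$ solve $\Delta\psi=-1$, with $\psi=0$ on $S_R$ and $\partial_\nu\psi=-1$ on $\partial M$. The function $\varphi_0=\varphi_\infty(R)+\varepsilon(1-e^{-\Lambda\psi})$ has $\mathfrak w>0$ if $4\Lambda>\sup|k|^2$. For small $\varepsilon$ the two functions meet along $S_R$ in a concave corner. We smooth it with a regularized minimum, which preserves $\mathfrak w>0$. Note that $|\nabla\varphi|^2+\varphi^2|k|^2\leq C\mathfrak w$.

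The conformal transformation laws are
\begin{gather*}
e^{2t\varphi}\mu_t=\mu-(n-1)t\Delta\varphi-\tfrac12(n-1)(n-2)t^2|\nabla\varphi|^2,\\
e^{t\varphi}J_t=J+(n-1)t\,k(\nabla\varphi,\cdot),\qquad e^{t\varphi}\theta_{\pm,t}=\theta_\pm+(n-1)t\,\partial_\nu\varphi .
\end{gather*}
So for small $t$ the data are strict, with $e^{2t\varphi}(\mu_t-|J_t|)\geq\mu-|J|+t\mathfrak w$. Also $P_t=P$ and $E_t=E+O(t)$. Finally, $e^{-t\varphi}\leq W_t/W\leq1$ and $|W_th_t-Wh|_g\leq Ct|\nabla\varphi||\nabla f|$. Therefore
\[
\big|(h-k)-\tfrac{W_t}{W}(h_t-k_t)\big|_{\bg}^2\leq Ct^2(|\nabla\varphi|^2+\varphi^2|k|^2)\leq Ct^2\mathfrak w
\]
with $C$ independent of $f$, and \eqref{transfer} follows.
\end{proof}

\begin{rmrk}\label{decayrmk}
Theorem \ref{PET} will be applied only to strict data with compactly supported $k$. For these, the differences between the decay hypotheses of the cited papers are immaterial. The density argument of Schoen and Yau \cite{SY2} makes the end harmonically flat, with arbitrarily small changes to $E$ and to the data near $\supp k$, and Lemma \ref{strict} restores strictness.
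\end{rmrk}

\subsection{Barriers}
For any $f$ write $w=\nabla f/W$, $q=(h-k)(w,\cdot)$, and $\Theta(f)=\Tr_{\bg}(h-k)$. Jang's equation is $\Theta=0$. The Schoen-Yau identity \cite{SY}, in the form valid for arbitrary $f$ \cite{BK}, reads
\begin{equation}\label{SYid}
\begin{split}
V&:=R_{\bg}+2\dv_{\bg}q-2|q|_{\bg}^2\\
&\phantom{:}=2(\mu-J(w))+|h-k|_{\bg}^2+\Theta^2+2\Theta\Tr_gk+2w(\Theta).
\end{split}
\end{equation}

Fix $a\in\R^n$, and put $W_a=\sqrt{1+|a|^2}$, $\gamma_{ij}=\delta_{ij}+a_ia_j$, and $\varrho=(\gamma_{ij}x^ix^j)^{1/2}$. The Euclidean Laplacian maps $W^{3,p}_{1-\sigma}(\R^n)$ onto $W^{1,p}_{-1-\sigma}(\R^n)$ \cite{Bartnik}. So we may solve $\gamma^{ij}\partial_{ij}\psi=\gamma^{ij}(\Gamma_{ij}^la_l+W_ak_{ij})$ near infinity with $\psi\in W^{3,p}_{1-\sigma}$. Let $f_0$ be a smooth function equal to $a\cdot x+\psi$ near infinity and to zero outside the end. The terms linear in the perturbation cancel in $\Theta(f_0)$, and thus
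\begin{equation}\label{f0}
|df_0-a|+r|\nabla^2f_0|=O(r^{-\sigma}),\qquad\Theta(f_0)=O(r^{-1-2\sigma}).
\end{equation}

For a covector $\eta$ let $G(\eta)=(g+\eta\otimes\eta)^{-1}$. We have $\varrho\nabla^2\varrho=\gamma-d\varrho^2+O(\varrho^{-\sigma})$, where $\gamma-d\varrho^2$ is nonnegative of rank $n-1\geq2$. Since $G(\eta)$ agrees with $g^{-1}$ on a hyperplane, for large $\varrho$
\begin{equation}\label{convex}
\varrho\,G^{ij}(\eta)\nabla_{ij}\varrho\geq c>0\qquad\text{for all }\eta .
\end{equation}
Fix $\beta$ with $\max\{1,\sigma\}<\beta<\min\{2\sigma,n-1\}$. The next lemma is a tilted version of the barrier construction in \cite{SY}.

\begin{lem}\label{barrier}
For large $R_0$ there is a positive decreasing function $b$, continuous on $[R_0,\infty)$ and smooth on $(R_0,\infty)$, with $b'(R_0^+)=-\infty$ and $b=O(\varrho^{1-\beta})$, such that
$\Theta(f_0+b(\varrho))<0<\Theta(f_0-b(\varrho))$ for $\varrho>R_0$.
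\end{lem}

\begin{proof}
For $y\geq0$ let $G=G(\eta)$ with $\eta=df_0\mp y\,d\varrho$. As $|\eta|_G\leq1$ and $df_0$ is bounded, $G(d\varrho,d\varrho)\leq C/(1+y^2)$. As $y\to0$ and $\varrho\to\infty$ we have $G(d\varrho,d\varrho)\to1$ and $\varrho G^{ij}\nabla_{ij}\varrho\to n-1>\beta$. Together with \eqref{convex}, this allows us to choose a smooth positive function $\kappa(y)$, equal to $\beta$ for small $y$ and to $c_1y^2$ for large $y$, such that
\[
\kappa(y)G(d\varrho,d\varrho)-\varrho\,G^{ij}\nabla_{ij}\varrho\leq-c_2<0
\]
for all $y$ and all large $\varrho$. Let $Y$ solve $tY'=-Y\kappa(Y)$ on $(1,\infty)$ with $Y(1^+)=\infty$. Then $Y=(2c_1\log t)^{-1/2}$ near $t=1$, and $Y$ is a positive multiple of $t^{-\beta}$ for large $t$. Define $b(\varrho)=\int_\varrho^\infty Y(s/R_0)\,ds$ and $y=-b'$, so that $b''=y\kappa(y)/\varrho$ and $y\geq c(\varrho/R_0)^{-\beta}$.

Both $G(\eta)$ and $\sqrt{1+|\eta|^2}\,G(\eta)$ are globally Lipschitz in $\eta$. By \eqref{f0} the functions $f_0\pm b$ therefore satisfy
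\[
\pm W\Theta(f_0\pm b)\leq-c_2y\varrho^{-1}+Cy\varrho^{-1-\sigma}+C\varrho^{-1-2\sigma}.
\]
Since $\beta<2\sigma$, the right side is negative on $\{\varrho>R_0\}$ when $R_0$ is large.
\end{proof}

\subsection{Existence of Solutions}
Assume now that the data are strict. If $\partial M=\emptyset$ let $\tilde M=M$. Otherwise obtain $\tilde M$ by attaching along $\partial M$ a second copy of $M$ whose end has been compactified by a point, and extend $g$ and $k$ smoothly in any way. Then $\tilde M$ is oriented, has one end and no boundary, and is spin if $M$ is. Set $f_0=0$ on the added part.

Let $s$ be the signed distance from $\partial M$, positive in $M$. Write $\partial M=\partial_+M\sqcup\partial_-M$ with $\theta_\pm<0$ on $\partial_\pm M$. Choose $s_0>0$ and $\delta\in(0,\frac12)$ so that $s$ is smooth and $f_0=0$ on $\{|s|\leq2s_0\}$, and so that the level sets there have $\theta_\pm\leq-3\delta$ near $\partial_\pm M$. Let $\varsigma$ be a smooth function supported in $\{|s|<s_0\}$ such that, near $\partial_\pm M$, we have $\pm\varsigma\geq0$ and $\pm\varsigma=\Lambda_0$ for $|s|\leq s_0/2$. The constant $\Lambda_0$ is fixed below. This term forces the solution to be large at the boundary, much as in \cite{AM,EichmairPlateau}. Finally let $\zeta:\tilde M\to[0,1]$ be smooth, compactly supported, and equal to $1$ outside $\{\varrho>R_0\}$.

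\begin{prop}\label{exist}
If $R_0$ and $\Lambda_0$ are large, then for all small $\tau>0$ the equation
\begin{equation}\label{jang}
\Theta(f)=\tau\zeta(f-f_0)-\varsigma
\end{equation}
has a smooth solution on $\tilde M$ with $f-a\cdot x\in W^{3,p}_{1-\sigma}$ in the end, and
\begin{equation}\label{heights}
|f-f_0|\leq b(R_0)\ \text{ on }\{\varrho\geq R_0\},\qquad|f-f_0|\geq\delta/\tau\ \text{ on }\{0\leq s\leq s_0\}.
\end{equation}
\end{prop}

\begin{proof}
For $t\in[0,1]$ and $R>R_0$ consider the problem
\begin{equation}\label{family}
\Tr_{\bg}(h-tk)=\tau\zeta(f-tf_0)-t\varsigma\ \text{ inside }\{\varrho=R\},\qquad f=tf_0\ \text{ on }\{\varrho=R\}.
\end{equation}
In Steps 1 and 2, $\tau$ is fixed and the constants may depend on it.

\emph{Step 1: gradient estimates.} We use the method of Korevaar and Simon (compare \cite[Appendix A]{BW}). Suppose $|f|$ is bounded on a compact domain. Then $H=\Tr_{\bg}h$ is bounded. Since $w(f)\geq0$ and $|\nabla_ww|_g\leq|d\log W|_{\bg}$, the equation gives $w(H)\geq-C-C|d\log W|_{\bg}$. The Jacobi equation of the graph in $(\tilde M\times\R,g+dt^2)$ now yields
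\[
\Delta_{\bg}W^{-1}=-\big(|h|_{\bg}^2+\operatorname{Ric}(w,w)+w(H)\big)W^{-1}\leq CW^{-1}+C|dW^{-1}|_{\bg}.
\]
Let $\phi$ be a smooth function and $\eta=e^{K(f-\phi)}-1$. At a positive interior maximum of $\eta W$ we get $\Delta_{\bg}\eta\leq C\eta+C|d\eta|_{\bg}$. As $\Delta_{\bg}(f-\phi)$ and $|d(f-\phi)|_{\bg}$ are bounded, this gives $K^2|d(f-\phi)|_{\bg}^2\leq C(1+K)$. But $|d(f-\phi)|^2_{\bg}\geq1-C/W$. So for large $K$ the value of $W$ at that point is bounded. Taking $\phi$ to be a very negative constant, we bound $W$ in terms of its boundary values. Taking $\phi<f-1$ at a given point and $\phi>f$ on the boundary of a ball around it, we get an interior bound.

\emph{Step 2: existence.} Consider the functions $tf_0\pm\Lambda(R-\varrho)$ on $\{R_0\leq\varrho\leq R\}$, continued by $tf_0\pm\Lambda(R-R_0)$ inside. By \eqref{f0} and \eqref{convex} they are strict super- and subsolutions of \eqref{family} on $\{\varrho>R_0\}$ whenever $\Lambda\geq1$, provided $R_0$ is large. The same is true inside when $\Lambda$ is large, because $\zeta=1$ there. Their corners are concave and convex respectively. The maximum principle thus bounds $f$, and its gradient on $\{\varrho=R\}$, uniformly in $t$. Step 1 and standard theory \cite[Chapters 6 and 13]{GT} bound all derivatives. The linearized Dirichlet problem is invertible since $\tau\zeta\geq0$, and $f=0$ is a solution for $t=0$. The continuity method gives a solution $f_R$ for $t=1$.

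The function $f_R-f_0-b$ has no positive maximum on $\{R_0\leq\varrho\leq R\}$. Indeed, it is negative at $\varrho=R$, it has slope $+\infty$ at $\varrho=R_0$, and an interior positive maximum would contradict Lemma \ref{barrier}. Arguing likewise from below, $|f_R-f_0|\leq b$ there. On the remaining compact region the maximum principle gives $|f_R-f_0|\leq\max\{b(R_0),C/\tau\}$. By the interior estimates, a subsequence converges as $R\to\infty$ to a solution $f$ of \eqref{jang} with $|f-f_0|\leq b$ on $\{\varrho\geq R_0\}$.

\emph{Step 3: decay.} Rescale the balls $B_x(|x|/2)$ to unit size and let $|x|\to\infty$. The metrics tend to $\gE$ in $C^1$, the mean curvatures of the graphs tend to zero, and the graphs approach a hyperplane of slope $a$ uniformly. Graphs of bounded mean curvature are almost minimizing boundaries, and such boundaries converge in $C^{1,\alpha}$ when their limit is a hyperplane; see \cite{Tamanini} and \cite[Appendix A]{EichmairPlateau}. Hence
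\[
\bg^{ij}\partial_{ij}(f-a\cdot x)=\bg^{ij}(\Gamma_{ij}^l\partial_lf+Wk_{ij})
\]
is uniformly elliptic near infinity, with scale invariant H\"older bounds on its coefficients. Since $\beta>\sigma$, the function $f-a\cdot x$ is $O(r^{1-\sigma})$ and lies in $L^p_{1-\sigma}$. Schauder estimates give $\partial^2f=O(r^{-1-\sigma})$. The $L^p$ estimates for this equation and its first derivatives then give $f-a\cdot x\in W^{3,p}_{1-\sigma}$.

\emph{Step 4: the collar.} We work near $\partial_+M$; near $\partial_-M$ change the signs of $f$, $k$, and $\varsigma$. On $\{|s|<s_0/2\}$ the function $F_1=\tau^{-1}+(s_0^2/4-s^2)^{1/2}$ has $\Theta(F_1)\geq-C_0$, with $C_0$ independent of $\tau$ and $\Lambda_0$. Its tangents at $|s|=s_0/2$ are vertical, so the minimum of $f-F_1$ is interior. If this minimum were negative, we would have $-C_0\leq\Theta(f)\leq1+\tau s_0-\Lambda_0$ there. Choosing $\Lambda_0>C_0+1+s_0$ excludes this, and so $f\geq1/\tau$ on $\partial_+M$.

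On $\{0\leq s<2s_0\}$ the function $F_2=2\delta\tau^{-1}(1-s/2s_0)^{1/2}$ satisfies
\[
\Theta(F_2)=-\theta_++O(\tau^2)>2\delta\geq\tau F_2-\varsigma .
\]
It lies below $f$ at $s=0$ and has a vertical tangent at $s=2s_0$. Thus $f\geq F_2$ by the maximum principle, and $F_2\geq\delta/\tau$ for $s\leq s_0$.
\end{proof}

\subsection{The Energy of the Graph}
When $a\neq0$ the scalar curvature of $\bg$ need not be integrable, so $\bg$ may have no ADM energy. The following combination does converge. For a flat metric $\gamma$ write $\mathbb U_\gamma(e)=\dv_\gamma e-d\Tr_\gamma e$.

\begin{lem}\label{flux}
With the unit normal and area element of $\gamma$,
\[
\lim_{R\to\infty}\int_{\{\varrho=R\}}\big(\mathbb U_\gamma(\bg-\gamma)+2q\big)(\nu)\,dA_\gamma=2(n-1)\omega_{n-1}E_a .
\]
\end{lem}

\begin{proof}
Linearize \eqref{SYid} at $(g,k,f)=(\delta,0,a\cdot x)$ in the direction $(e,k,\psi)$. Denoting linearized quantities by a dot, and putting $w_a=a/W_a$ and $\pi=k-(\Tr_\delta k)\delta$, we obtain the identity
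\[
\dv_\gamma\big(\mathbb U_\gamma(\dot{\bg})+2\dot q\big)-2\dv_\delta(\dot\Theta\,w_a)=\dv_\delta\big(\mathbb U_\delta(e)-2\pi(w_a,\cdot)\big)
\]
on $\R^n$. Apply it to smooth extensions of $e=g-\delta$, $k$, and $\psi=f-a\cdot x$ from the end to $\R^n$, and integrate over $\{\varrho\leq R\}$ against $dV_\gamma=W_a\,dx$. The ADM integrals may be computed on these ellipsoids \cite{Bartnik}, so the right side tends to $2(n-1)\omega_{n-1}(W_aE-a\cdot P)$. On the boundary $\mathbb U_\gamma(\dot{\bg})$, $\dot q$, and $\dot\Theta$ differ from $\mathbb U_\gamma(\bg-\gamma)$, $q$, and $\Theta=0$ by $O(R^{-1-2\sigma})$. These errors do not contribute, since $1+2\sigma>n-1$.
\end{proof}

\section{Shielding and the Conformal Deformation}\label{sec4}

The next proposition turns strict data into strict data, so it can be iterated. In this section norms and operators without a subscript refer to $\bg$.

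\begin{prop}\label{conf}
Let $(M,g,k)$ be strict and $a\in\R^n$. There are smooth functions $f$, $u$, $\chi$ and a compactly supported symmetric tensor $\tilde k$ on $\tilde M$ with the following properties.
\begin{enumerate}
\item $u>0$, and in the end $f-a\cdot x\in W^{3,p}_{1-\sigma}$ and $u-1\in W^{2,p}_{-\sigma}$.
\item $\chi=1$ near infinity, and $\supp\chi$ lies in the interior of $M$ and is disjoint from $\supp\tilde k$.
\item With $\tilde g=u^{4/(n-1)}\bg$ and the coordinates $\tilde x=\gamma^{1/2}x$, the data $(\tilde M,\tilde g,\tilde k)$ are strict, and $\tilde P=0$ and $0\leq\tilde E\leq E_a$.
\item One has
\begin{equation}\label{energy}
\int_{\tilde M}\Big(|du|^2+u^2|d\chi|^2+\chi^2u^2\big(|h-k|^2+\mu-|J|_g\big)\Big)dV_{\bg}\leq2(n-1)\omega_{n-1}E_a .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: shielding.} Let $f$ be given by Proposition \ref{exist} and put $z=f-f_0$. Let $\epsilon_0>0$ be the minimum of $\mu-|J|_g$ on $M\cap\supp\zeta$. Choose $\epsilon_1\in(0,\delta)$ with $2\epsilon_1|\Tr_gk|\leq\epsilon_0/4$ on $M$, and set
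\[
T=\epsilon_1/(3\tau),\qquad U=\{x\in M:|z|<3T\}.
\]
By \eqref{heights} the set $U$ avoids $\{0\leq s\leq s_0\}$. So $U$ is open in $\tilde M$, $|z|=3T$ on $\partial U$, and $\Theta=\tau\zeta z$ on $U$. For small $\tau$ we also have $|z|<T$ on $\{\varrho\geq R_0\}$. Since $w(f)\geq0$ and $|z|\leq b(R_0)$ on $\supp d\zeta$, we have $w(\Theta)\geq-C\tau$ on $U$. Hence for small $\tau$, \eqref{SYid} gives
\begin{equation}\label{Vlower}
V\geq2(\mu-J(w))+|h-k|^2-\tfrac12\epsilon_0\mathbf 1_{\supp\zeta}\qquad\text{on }U.
\end{equation}

Note that $|dz|\leq C_1$ independently of $\tau$. If $T$ is large, we can therefore choose $\chi$ with values in $[0,1]$ to be a function of $|z|$ on $U$, equal to $1$ for $|z|\leq T$, vanishing for $|z|\geq2T$ and outside $U$, and with $|d\chi|^2\leq\epsilon_0/8$. Put
\[
Q=\chi^2\big(\mu-J(w)+|h-k|^2\big)+|d\chi|^2\geq0 .
\]
The solutions of $C_1l'=l^2+\epsilon_0/(8(n-1))$ with zero initial value blow up after a time that does not depend on $\tau$. So if $T$ is large enough, then for \emph{every} $\Lambda>0$ there is a smooth nondecreasing function $l$, equal to $0$ near $(-\infty,2T]$ and to $\Lambda$ near $[3T,\infty)$, with $C_1l'\leq l^2+\epsilon_0/(8(n-1))$.

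Now fix $\tau$, and then choose $\Lambda$ so that $V+2(n-1)\Lambda^2>0$ on the compact set $\tilde M\setminus U$. Define $\lambda=l(|z|)$ on $U$ and $\lambda=\Lambda$ elsewhere. The supports of $d\chi$ and $d\lambda$ lie in $M\cap\supp\zeta$. By \eqref{Vlower}, and because $\frac12+\frac18+\frac14<1$,
\begin{equation}\label{shield}
V-Q+2(n-1)\big(\lambda^2-|d\lambda|\big)>0\qquad\text{on all of }\tilde M .
\end{equation}

\emph{Step 2: the conformal factor.} Let $\mathcal V=2|q|^2-2\dv q+Q$, which lies in $L^p_{-2-\sigma}$. If $\phi$ is compactly supported and Lipschitz, or if $\phi\in W^{2,p}_{-\sigma}$, then
\begin{equation}\label{form}
\int4|d\phi|^2+\mathcal V\phi^2=\int2|d\phi|^2+2|d\phi+\phi q|^2+Q\phi^2 .
\end{equation}
The operator $-4\Delta+\mathcal V:W^{2,p}_{-\sigma}\to L^p_{-2-\sigma}$ is Fredholm of index zero \cite{Bartnik}, and it is injective by \eqref{form}. So there is a smooth solution of $4\Delta u=\mathcal Vu$ with $u-1\in W^{2,p}_{-\sigma}$. Taking $\phi=\min\{u,0\}$ in \eqref{form} shows that $u\geq0$, and $u>0$ by the strong maximum principle.

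Write $\tilde g=e^{2\varphi}\bg$ with $\varphi=\frac2{n-1}\log u$, and set $\tilde k=\lambda e^{-\varphi}\tilde g$. Then
\begin{gather*}
e^{2\varphi}R_{\tilde g}=V-Q+(n-1)|d\varphi|^2,\\
2\tilde\mu=R_{\tilde g}+n(n-1)\lambda^2e^{-2\varphi},\qquad\tilde J=-(n-1)\,d(\lambda e^{-\varphi}).
\end{gather*}
It follows that
\begin{align*}
2e^{2\varphi}\big(\tilde\mu-|\tilde J|_{\tilde g}\big)&\geq V-Q+(n-1)\big(|d\varphi|^2+n\lambda^2-2\lambda|d\varphi|-2|d\lambda|\big)\\
&\geq V-Q+2(n-1)\big(\lambda^2-|d\lambda|\big),
\end{align*}
which is positive by \eqref{shield}. Near infinity $\tilde k=0$ and $V-Q=\mu-J(w)$. Hence $\tilde\mu$ and $\tilde J$ are integrable and $\tilde P=0$. Thus the new data are strict, and $\tilde E\geq0$ by Theorem \ref{PET}.

\emph{Step 3: the energy.} We have $\mathbb U_\gamma(\tilde g-\gamma)=\mathbb U_\gamma(\bg-\gamma)-4\,du+O(\varrho^{-1-2\sigma})$. Multiplying the equation for $u$ by $u$ and integrating by parts gives
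\[
\lim_{R\to\infty}\int_{\{\varrho=R\}}(4\,du+2q)(\nu)=\int_{\tilde M}2|du|^2+2|du+uq|^2+Qu^2 .
\]
By Lemma \ref{flux} the left side equals $2(n-1)\omega_{n-1}(E_a-\tilde E)$. This proves $\tilde E\leq E_a$ and \eqref{energy}.
\end{proof}

\section{Coordinates on the Base Manifold}\label{sec5}

From now on $C$ denotes a constant depending only on $n$, unless stated otherwise.

\begin{prop}\label{coord}
Let $(M,g,k)$ be strict, let $a\in\R^n$, and let $f$ be as in Proposition \ref{conf}. There are a locally Lipschitz function $\xi\geq0$ on $\R^n$ tending to zero at infinity, and a smooth embedding $X$ of $\{\xi<1\}$ into the interior of $M$, which maps neighborhoods of infinity onto neighborhoods of infinity, such that
\begin{gather}
(1+\xi)^{-2}\gE\leq X^*\bg\leq(1+\xi)^2\gE,\label{bilip}\\
\int_{\R^n}|\nabla\xi|^2dx+\int_{\operatorname{Im}X}\big(|h-k|_{\bg}^2+\mu-|J|_g\big)dV_{\bg}\leq CE_a .\label{cap}
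\end{gather}
\end{prop}

\begin{proof}
Let $u$, $\chi$, $\tilde g$, $\tilde k$ be as in Proposition \ref{conf}. Apply that proposition again, now to $(\tilde M,\tilde g,\tilde k)$, with each of the coordinate unit vectors as slope. We obtain functions $y^i,u_i,\chi_i$ for $1\leq i\leq n$, with $y^i-\tilde x^i\in W^{3,p}_{1-\sigma}$. They satisfy \eqref{energy} for the metrics $\tilde g+(dy^i)^2$, with $\sqrt2\tilde E\leq\sqrt2E_a$ in place of $E_a$. Put $Y=(y^1,\dots,y^n)$ and
\[
\Psi=|u-1|+|\chi-1|+\sum_i\big(|u_i-1|+|\chi_i-1|\big)+\sum_{i,j}\big|\tilde g(dy^i,dy^j)-\delta^{ij}\big| .
\]
This function is locally Lipschitz and tends to zero at infinity.

Let $\mathcal G=\{\Psi\leq c\}$ with $c=c(n)$ small. Then $\mathcal G$ lies in the interior of $M$, and $\tilde k=0$ on $\mathcal G$. There the map $Y$ is a local diffeomorphism with $|Y^*\gE-\bg|_{\bg}\leq C\Psi$. The metrics $\bg$, $\tilde g$, and $\tilde g+(dy^i)^2$ are comparable on $\mathcal G$ with dimensional constants, and all the weights in \eqref{energy} are close to $1$. In particular the second application of \eqref{energy} bounds $\int_{\mathcal G}|\nabla^2_{\tilde g}y^i|^2$. Adding the $n+1$ estimates gives
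\begin{equation}\label{Psi}
\int_{\mathcal G}\big(|d\Psi|_{\bg}^2+|h-k|_{\bg}^2+\mu-|J|_g\big)dV_{\bg}\leq CE_a .
\end{equation}

It remains to deal with the possibility that $Y$ is not injective on $\mathcal G$. Since $Y-\tilde x=o(\varrho)$ and $dY$ tends to the identity, $Y$ is proper and every point far out in $\R^n$ has exactly one preimage. For $y\in\R^n$, list the values of $\Psi$ on the finite set $Y^{-1}(y)\cap\mathcal G$ with multiplicity, and append the number $c$ twice. Let $\psi_1(y)\leq\psi_2(y)$ be the two smallest entries of the list.

Fix $y_0$, and let $X_\alpha$ be the local inverses of $Y$ at the points of $Y^{-1}(y_0)\cap\mathcal G$. By properness, for $y$ near $y_0$ every preimage in $\mathcal G$ is one of the $X_\alpha(y)$. So near $y_0$ the functions $\psi_1,\psi_2$ are the two smallest among $c$, $c$, and the functions $\min\{\Psi\circ X_\alpha,c\}$. They are therefore locally Lipschitz. Almost everywhere, each $\nabla\psi_i$ is zero or equals $\nabla(\Psi\circ X_\alpha)$ for some $\alpha$ with $X_\alpha(y)\in\mathcal G$. The area formula and \eqref{Psi} give $\int|\nabla\psi_1|^2+|\nabla\psi_2|^2\leq CE_a$. At infinity $\psi_1\to0$ and $\psi_2=c$.

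Define $\xi=C_2(\psi_1+c-\psi_2)$, where $C_2\geq1/c$ is a large dimensional constant. Where $\xi<1$ we have $\psi_1<\psi_2$. So there is a unique point $X(y)\in Y^{-1}(y)\cap\mathcal G$ at which $\Psi$ is least. Locally $X$ coincides with one of the $X_\alpha$, and $Y\circ X$ is the identity. Thus $X$ is a smooth embedding. Finally $\Psi\circ X=\psi_1\leq\xi/C_2$, which gives \eqref{bilip}.
\end{proof}

\section{Excision with Optimal Area}\label{sec6}

This section takes place entirely in $\R^n$. Removing all of $\{\xi>\epsilon\}$ would cost an area that grows as $\epsilon\to0$. We remove only its small scale part, and show that the rest lies in a controlled number of unit balls.

\begin{lem}\label{excise}
Let $\xi\geq0$ be locally Lipschitz on $\R^n$, tend to zero at infinity, and satisfy $\int|\nabla\xi|^2\leq C_0$. Let $0<\epsilon<\frac12$. There is a closed smooth domain $\mathcal D\subset\{\xi<\frac12\}$ with bounded complement such that, with $C=C(n,C_0)$:
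\begin{enumerate}
\item $\Hm(\partial\mathcal D)\leq C$;
\item $\mathcal D\cap\{\xi>\epsilon\}$ is covered by at most $C\epsilon^{-N}$ unit balls;
\item any two points of $\mathcal D$ are joined in $\mathcal D$ by a path made of one line segment and two arcs of length at most $C$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: separating scales.} Let $\xi'$ be the mollification of $\xi$ at scale $\epsilon^2$. Then $\|\xi-\xi'\|_{L^2}\leq C\epsilon^2$ and $\|\nabla\xi'\|_{L^2}\leq C$, and the Sobolev inequality gives $\|\xi\|_{L^{2^*}}\leq C$ with $2^*=\frac{2n}{n-2}\leq6$. Put
\[
\Xi=\max\{2\xi,\;2(\xi-\xi')/\epsilon\}.
\]
The sets $\{\xi>\frac14\}$ and $\{\xi-\xi'>\frac\epsilon4\}$ have volumes at most $C$ and $C\epsilon^2$. By the Cauchy-Schwarz inequality $\int_{\{\Xi>1/2\}}|\nabla\Xi|\leq C$. The coarea formula provides $t_0\in(\frac12,\frac34)$ for which the compact set $S=\{\Xi=t_0\}$ has $\Hm(S)\leq C$. Let $\mathcal U=\{\Xi<t_0\}$.

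On $\{\Xi<1\}$ we have $\xi<\frac12$, and there $\xi>\epsilon$ implies $\xi'>\epsilon/2$. If $\xi'(y)>\epsilon/2$, then the integral of $\xi^{2^*}$ over $B_y(\epsilon^2)$ is at least $c\,\epsilon^{2^*+2n}$. So a maximal $1$-separated set of such points has at most $C\epsilon^{-N}$ elements. Hence (2) holds for any $\mathcal D\subset\{\Xi<1\}$.

\emph{Step 2: removing poorly connected points.} If $\mathcal Q,\mathcal Q'$ are cubes of side $R$ and $S'$ is compact, then
\begin{equation}\label{see}
\big|\{(x,y)\in\mathcal Q\times\mathcal Q':[x,y]\cap S'\neq\emptyset\}\big|\leq C(n)R^{n+1}\Hm(S').
\end{equation}
Indeed $y-x$ ranges over a cube of side $2R$. For fixed $y-x$, the point $x$ lies on a line in that direction through $S'$, and so in a subset of $\mathcal Q$ of volume at most $\sqrt nR\,\Hm(S')$.

Tile $\R^n$ by cubes of side $R$, to be chosen. Call $x\in\mathcal U$ \emph{good} if $[x,y]\subset\mathcal U$ for at least half, in measure, of the points $y$ in its cube. Apply \eqref{see} to each cube $\mathcal Q=\mathcal Q'$ with $S'=S\cap\overline{\mathcal Q}$ and sum. This shows that the points of $\mathcal U$ that are not good have volume at most $CR$.

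Let $\mathsf d$ be the distance to the set of good points in the length metric of $\mathcal U$, truncated at $2\sqrt nR$. Then $\int_{\mathcal U}|\nabla\mathsf d|\leq CR$. So there is $t_1\in(\sqrt nR,2\sqrt nR)$ with $\Hm(\{\mathsf d=t_1\})\leq C$. The open set $\mathcal O=\{x\in\mathcal U:\mathsf d<t_1\}$ has bounded complement, and $\Hm(\partial\mathcal O)\leq C$ with $C$ independent of $R$.

Every $x\in\mathcal O$ is joined within $\mathcal O$ to a good point by an arc of length less than $t_1$. The segments in $\mathcal U$ issuing from that point inside its cube are shorter than $t_1$, so they also lie in $\mathcal O$. Thus there is a subset $\mathcal O_x$ of a cube, of volume at least $R^n/2$, all of whose points are joined to $x$ in $\mathcal O$ by arcs of length at most $3\sqrt nR$. Fix $R=R(n,C_0)$ so large that $R^{2n}/4$ exceeds the right side of \eqref{see} for $S'=\partial\mathcal O$. Then for any $x,y\in\mathcal O$ some segment from $\mathcal O_x$ to $\mathcal O_y$ misses $\partial\mathcal O$, and hence lies in $\mathcal O$. So $\mathcal O$ has property (3).

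\emph{Step 3: smoothing.} Cover $\partial\mathcal O$ by finitely many small open balls that meet it and have closures in $\{\Xi<1\}$. We may take their boundary spheres to be in general position and of total area at most $C$. The union of $\mathcal O$ with these balls is a domain with corners, bounded by pieces of the spheres. Round off the corners by enlarging this domain slightly, and let $\mathcal D$ be the closure. Then (1) holds. Every point of $\mathcal D$ is joined to $\mathcal O$ within $\mathcal D$ by an arc of length at most $1$, so (3) persists.
\end{proof}

\section{Intrinsic Flat Estimates for the Base}\label{sec7}

\subsection{Folding the Graph}
We want to push the interior of $Z$ far away in the base. Attaching a tall cylinder over $\partial Z$ is not enough. Horizontal curves on it are measured with $g$, which may be much smaller than $\bg$, and so they could be shortcuts. We use many shallow folds instead.

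\begin{lem}\label{fold}
Let $Z$ be an excised set, $f\in C^\infty(M)$, and $L,\epsilon>0$. Then $f$ can be modified inside $Z$ so that the new base satisfies
\begin{gather}
\min\{L,(1+\epsilon)^{-1}\hat d(x,y)\}\leq d_{\bg}(x,y)\leq\hat d(x,y)\qquad\text{for }x,y\in M\setminus Z,\label{fold1}\\
\vol_{\bg}\big(Z\cap T_L(M\setminus Z)\big)\leq5L\area_{\bg}(\partial Z).\label{fold2}
\end{gather}
\end{lem}

\begin{proof}
Let $S=\partial Z$, with metric $g_S$ induced by $g$, and put $W_S=(1+|d(f|_S)|_{g_S}^2)^{1/2}$. For small $\delta$ let $\mathcal C=S\times[0,\delta^2]\subset\overline Z$ be the $g$-geodesic collar, with coordinates $(x,s)$. Choose an integer $l$ with $L\leq l\delta\leq2L$. Let $\vartheta\in C_c^\infty((0,\delta^2))$ go monotonically from $0$ to $\delta$ and back exactly $l$ times. Replace $f$ on $\mathcal C$ by $\check f=f+W_S(x)\vartheta(s)$. The error terms below depend on $g$, $f$, and $S$, but not on $\vartheta$.

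The map $\Pi(x,s)=(x,\check f(x,s))$, from $(\mathcal C,g+d\check f^2)$ to $(S\times\R,g_S+dt^2)$, increases lengths by a factor of at most $1+O(\delta)$. The graph $\Gamma$ of $f|_S$ is isometric to $(S,\bg)$, and the signed distance from $\Pi(x,s)$ to $\Gamma$ is $\vartheta(s)+O(\delta^2)$. So a curve crossing $\mathcal C$ has length at least $(1-O(\delta))\,2l\delta\geq L$.

Composing $\Pi$ with the nearest point projection to $\Gamma$ gives a retraction of $\mathcal C$ onto $S$ that increases lengths by a factor of at most $1+O(\delta)$. A curve of length less than $L$ starting outside $Z$ stays in $(M\setminus Z)\cup\mathcal C$, and we may apply the retraction to it. This proves \eqref{fold1}. The set in \eqref{fold2} lies in $\mathcal C$, whose volume is
\[
\int_{\mathcal C}\sqrt{1+|\nabla\check f|^2}\,dV_g\leq\int_{\mathcal C}\big(O(1)+W_S|\vartheta'|\big)dV_g\leq4L\area_{\bg}(S)+O(\delta^2).\qedhere
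\]
\end{proof}

\subsection{Estimating the Flat Distance}
We use two standard facts about $d_{\mathcal F}$ \cite{SW}. First, sets $\Omega,\Omega'$ of finite perimeter in one oriented Riemannian manifold satisfy
\begin{equation}\label{symdiff}
d_{\mathcal F}(\Omega,\Omega')\leq\vol(\Omega\,\triangle\,\Omega').
\end{equation}
The second is the following homotopy estimate.

\begin{lem}\label{flat}
Let $\Omega$ be a precompact set of finite perimeter in an oriented Riemannian manifold with distance $d$. Let $\Phi$ be an orientation preserving embedding into $\R^n$ of a smooth domain containing $\overline\Omega$, whose differential distorts lengths by at most a factor $2$. If $|d(x,y)-|\Phi(x)-\Phi(y)||\leq\lambda$ on $\Omega$, then
\[
d_{\mathcal F}(\Omega,\Phi(\Omega))\leq C\lambda\big(\vol(\Omega)+\area(\partial\Omega)\big).
\]
\end{lem}

\begin{proof}
The maps $\iota_0(x)=d(x,\cdot)$ and $\iota_1(x)=|\Phi(x)-\Phi(\cdot)|$ give isometric embeddings of $\Omega$ and $\Phi(\Omega)$ into $\ell^\infty(\Omega)$. They differ by at most $\lambda$ and have pointwise Lipschitz constants at most $2$. Let $\iota$ be the linear homotopy between them. Then the difference of the two image currents is $\partial\iota_\#([0,1]\times\Omega)+\iota_\#([0,1]\times\partial\Omega)$. The two pushforwards have masses at most $C\lambda\vol(\Omega)$ and $C\lambda\area(\partial\Omega)$.
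\end{proof}

\section{The Spherically Symmetric Case}\label{sec8}

\begin{proof}[Proof of Theorem \ref{sph}]
Write $g=ds^2+\rho^2g_{S^{n-1}}$, and let $k_n,k_t$ be the radial and tangential eigenvalues of $k$. Put $\mathsf a=\rho_s$ and $\mathsf b=\rho k_t$. The absence of interior horizons means that $\mathsf a>|\mathsf b|$ in the interior. The constraint equations are
\begin{equation}\label{constr}
\mathsf a_s=\mathsf bk_n+\frac{n-2}{2\rho}(1-\mathsf a^2+\mathsf b^2)-\frac{\rho\mu}{n-1},\qquad
\mathsf b_s=\mathsf ak_n-\frac{\rho J(\partial_s)}{n-1}.
\end{equation}
The Misner-Sharp mass $\frac12\rho^{n-2}(1-\mathsf a^2+\mathsf b^2)$ has derivative $\rho^{n-1}(\mathsf a\mu-\mathsf bJ(\partial_s))/(n-1)\geq0$ and tends to $m$. So it is at most $m$.

Let $v=f_s/W$, and define
\[
\mathsf x=W(\mathsf a-v\mathsf b),\qquad\mathsf t=W(\mathsf b-v\mathsf a).
\]
Then $\mathsf x^2-\mathsf t^2=\mathsf a^2-\mathsf b^2$ and $\mathsf x>|\mathsf t|$. A prime will denote the derivative with respect to $\bg$-arclength $\bar s$, so that $\rho'=\mathsf a/W=\mathsf x+v\mathsf t$. Relative to $\bg$, the tangential eigenvalue of $h-k$ is $-\mathsf t/(W\rho)$ and the radial one is $v_s-k_n/W^2$. Jang's equation says that the latter equals $(n-1)\mathsf t/(W\rho)$. Combining this with \eqref{constr} and $\mu\geq|J|_g$ gives
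\begin{equation}\label{ode}
|h-k|^2_{\bg}=n(n-1)\frac{\mathsf t^2}{W^2\rho^2},\qquad
\rho\,\mathsf x'\leq\frac{n-2}2(1-\mathsf x^2)-\frac n2\mathsf t^2 .
\end{equation}

We claim that $\mathsf x\leq1$. If $\mathsf x>1$ somewhere, then by \eqref{ode} it increases as we move inward. This is impossible if there is a pole, where $\mathsf x\to1$. If there is a horizon, then $\bar s$ ranges down to $-\infty$ along the cylindrical end \cite[Corollary 4.2]{BKS}, with $\rho$ bounded. Then \eqref{ode} would force $\mathsf x$ to blow up at a finite value of $\bar s$. This proves the claim. Since $1-\mathsf x^2+\mathsf t^2\leq2m\rho^{2-n}$, we obtain
\begin{equation}\label{xt}
0\leq1-\mathsf x\leq2m\rho^{2-n},\qquad\mathsf t^2\leq2m\rho^{2-n}.
\end{equation}

Next, $\rho'\geq(1-|v|)\mathsf x\geq\mathsf x/(2W^2)$, and hence $\mathsf t^2/W^2\leq\mathsf x/W^2\leq2\rho'$. This controls the inner region, however long it is:
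\[
\int_{\{\rho^{n-2}\leq16m\}}\frac{\mathsf t^2}{W^2}\rho^{n-3}d\bar s\leq\frac{32m}{n-2}\leq32m .
\]
On $\{\rho^{n-2}\geq16m\}$ we have $\rho'\geq\frac12$ by \eqref{xt}. The quantity $\mathcal M=\rho^{n-2}(1-\mathsf x)$ lies in $[0,2m]$, and \eqref{ode} gives
\begin{align*}
\mathcal M'&\geq\rho^{n-3}\Big(\frac n2\mathsf t^2+(n-2)(1-\mathsf x)v\mathsf t-\frac{n-2}2(1-\mathsf x)^2\Big)\\
&\geq\rho^{n-3}\big(\mathsf t^2-(n-2)(1-\mathsf x)^2\big).
\end{align*}
Integrating over this region and using \eqref{xt},
\[
\int\mathsf t^2\rho^{n-3}d\bar s\leq2m+8(n-2)m^2\int_{\{\rho^{n-2}\geq16m\}}\rho^{1-n}d\rho\leq3m .
\]
(If $m=0$, then $\mathsf t=0$ by \eqref{xt}.) Together with \eqref{ode}, these two bounds prove \eqref{sphest}.

Now let $m_j\to0$, and choose $t_j\to0$ with $m_jt_j^{2-n}\to0$. Since $\bg=(\rho')^{-2}d\rho^2+\rho^2g_{S^{n-1}}$, \eqref{xt} shows that $\{\rho\geq t_j\}$ is $(1+o(1))$-bi-Lipschitz to the exterior of $B_0(t_j)$. In either space, a curve with endpoints in this region can be rerouted to stay in it at a cost of at most $\pi t_j$. So Lemma \ref{flat} applies to the annuli $\{t_j\leq\rho\leq\rho_A\}$ with $\lambda\to0$. These annuli lie in $T_D(\Sigma_A^j)$ for large $j$, and their volumes tend to that of $B_0(\rho_A)$. As $\rho$ is monotone, the rest of $\Omega_A^j\cap T_D(\Sigma_A^j)$ has volume at most $D\omega_{n-1}t_j^{n-1}$. With \eqref{symdiff} this gives \eqref{VF}.
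\end{proof}

\section{Proofs of Theorems \ref{quant} and \ref{main}}\label{sec9}

\begin{proof}[Proof of Theorem \ref{quant}]
By \eqref{Ea} there is $a$ with $E_a<\mm$. Suppose first that the data are strict, and take $f$, $\xi$, $X$ from Proposition \ref{coord}. The function $\xi(\ell\,\cdot)$ has Dirichlet energy at most $C$. Apply Lemma \ref{excise} to it and scale back to obtain a domain $\mathcal D$. Set $Z=M\setminus X(\mathcal D)$ and $\Phi=X^{-1}$. Then (i)--(iii) follow from \eqref{bilip}, \eqref{cap}, and Lemma \ref{excise}, with the factor $\frac32$ in place of $2$.

For (iv), note that the orthogonal projection of the exceptional balls to any line has measure at most $C\epsilon^{-N}\ell$. Hence any path in $\mathcal D$ from $\Phi(x)$ to $\Phi(y)$ has Euclidean length at least $|\Phi(x)-\Phi(y)|-C\epsilon^{-N}\ell$ outside these balls. With (iii) this gives the lower bound for $\hat d$. The path in Lemma \ref{excise}(3) gives the upper bound, since its segment has length at most $|\Phi(x)-\Phi(y)|+C\ell$ and meets the balls in length at most $C\epsilon^{-N}\ell$.

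For general admissible data, apply the strict case with $\epsilon/3$ to the data $(g_t,k_t)$ of Lemma \ref{strict}. Here $t$ is so small that $E_a<\mm$ still holds. We have $\bg\leq\bg_t\leq e^{2t\sup\varphi}\bg$ whatever $f$ is, so (i), (iii), and (iv) pass to $\bg$ when $t$ is small. Statement (ii) follows from \eqref{transfer}.

If $k=0$ and $\partial M=\emptyset$, we may take $a=0$ and $f_0=0$. Then $f=0$ solves \eqref{jang}, as asserted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ell_j=\mm_j^{1/(n-2)}$. Apply Theorem \ref{quant} with $\epsilon_j=\min\{\frac14,\ell_j^{1/(2N)}\}$, and then modify $f_j$ inside $Z_j$ by Lemma \ref{fold}, with $\epsilon_j$ and $L_j=1/\ell_j$. The modification changes nothing on $M_j\setminus Z_j$, so \eqref{mainest} holds. Moreover
\[
\epsilon_j\to0,\qquad\epsilon_j^{-N}\ell_j\to0,\qquad L_j\to\infty,\qquad L_j\area_{\bg_j}(\partial Z_j)\to0 .
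\]
After composing with a reflection, we may assume that $\Phi_j$ preserves orientation.

Let $\mathcal D_j$ be the image of $\Phi_j$. Its boundary has area at most $C\ell_j^{n-1}$, so by the isoperimetric inequality its complement has volume at most $C\ell_j^n$. The exceptional balls in (iii) also have total volume tending to zero. Hence the density of $(\Phi_j)_\#dV_{\bg_j}$ tends to $1$ in $L^1_{loc}(\R^n)$. Together with (iv), this proves (c).

Fix $A$. We have $\vol_{\bg_j}(\Omega_A^j)\to\vol(B_0(\rho_A))$, and the areas of $\partial\Omega_A^j$ are bounded. By (iv) and \eqref{fold1}, Lemma \ref{flat} applies to $\Omega_A^j$ with $\lambda\to0$. Using \eqref{symdiff} in $\R^n$, we conclude that
\[
(\Omega_A^j,\bg_j)\VFto(B_0(\rho_A),\gE).
\]
For each $x\in\Omega_A^j$ there is a point of $\mathcal D_j\setminus B_0(\rho_A)$ within distance $\rho_A+o(1)$ of $\Phi_j(x)$, uniformly in $x$. By (iv), a curve in $M_j\setminus Z_j$ of length at most $\rho_A+o(1)$ joins $x$ to the preimage of that point, and this curve meets $\Sigma_A^j$. So $\Omega_A^j\subset T_D(\Sigma_A^j)$ for large $j$ when $D>\rho_A$, which proves (a).

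Finally, by \eqref{fold2} the part of $Z_j$ within any fixed distance of $M_j\setminus Z_j$ has volume tending to zero. By (iv) and \eqref{fold1}, the part of $B_{\bg_j}(o_j,\rho_A)$ outside $Z_j$ lies between $\Phi_j^{-1}(B_0(\rho_A-o(1)))$ and $\Phi_j^{-1}(B_0(\rho_A+o(1)))$. Thus both $B_{\bg_j}(o_j,\rho_A)$ and $(\Omega_A^j\cup Z_j)\cap T_D(\Sigma_A^j)$ differ from $\Omega_A^j$ by sets whose volumes tend to zero. They have finite perimeter for almost all radii, and (b) follows from \eqref{symdiff}.
\end{proof}

\end{document}
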